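\documentclass[a4paper,12pt,twoside]{article}
\usepackage{amssymb, amsmath}
\newtheorem{The}{Theorem}[subsection]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newtheorem{Ex}[The]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\vspace{2ex}}
\begin{document}

\begin{center}
{\Large\bf Attenuation of Singularities by the Canonical Class\\[1ex]
and Extension of Pluricanonical Jets}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3ex}

\noindent{\small{\bf Abstract.} Let $T$ be a closed positive $(1,1)$-current on a compact K\"ahler manifold $X$. Demailly's regularization theorem removes the small singularities of $T$, at a cost measured by the curvature of the tangent bundle. We prove that the canonical class can pay this cost instead, up to a correction that depends only on the rational curves of $X$. Three consequences follow. The first is a vanishing theorem for the $L^{2/m}$ multiplier ideals of an arbitrary plurisubharmonic weight, which extends jets of pluricanonical sections from nonreduced subvarieties. The second is a self-intersection inequality in which the tangent bundle does not appear. The third is an explicit lower bound, at every point, for the Seshadri constants of transcendental adjoint classes. The proof combines approximation by analytic singularities with the relative minimal model program and the K\"ahler cone theorem.}

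\vspace{3ex}

\subsection{Introduction}\label{s:intro}

The $L^2$ extension theorem of Ohsawa and Takegoshi ([OT87]) and Manivel ([Man93]) was extended to jets by Popovici ([Pop05]). Demailly ([Dem16]) and Cao, Demailly and Matsumura ([CDM17]) then treated the nonreduced subvarieties defined by multiplier ideals. All these theorems start from a weight having the right pole along the subvariety. The weights that one can construct from numerical information usually have other poles as well, and the main difficulty in the applications is to get rid of them.

The general tool for this is Demailly's attenuation of singularities ([Dem92]). It erases the Lelong numbers below a level $c$ and adds $c\,u$ to the cohomology class, where $u$ is a class such that $T_X$ twisted by $u$ is nef. (Regularization of currents is also the use to which the jet extension theorem is put in [Pop08].) The class $u$ is the weak point of the method, since it reflects the whole curvature tensor of $X$. On a projective manifold, Demailly ([Dem93]) bounds it in terms of $K_X$ by means of a very ample adjoint line bundle. This device is not available for transcendental classes. The aim of this paper is to replace the tangent bundle by the canonical bundle in the attenuation theorem itself.

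Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and use the same symbol for a line bundle and its first Chern class. If $T$ is a closed positive $(1,1)$-current with local potential $\varphi$, then $\cI(T)$ is the ideal of germs $f$ such that $|f|^2e^{-\varphi}$ is locally integrable, and $V(\cI(T))$ is its zero set. A {\it divisor over $X$} is a prime divisor $E$ on a smooth modification $\pi:Y\to X$. Its {\it centre} is $\pi(E)$, its log discrepancy is $a(E)=1+\ord_EK_{Y/X}$, and $\nu_E(T)$ is the generic Lelong number of $\pi^\star T$ along $E$.

\begin{Def}\label{d:adm}
A class $\gamma\in H^{1,1}(X,\mathbb R)$ is {\rm admissible} if it is nef and $\gamma\cdot C\geq 2n$ for every rational curve $C\subset X$. We then set $u:=K_X+\gamma$.
\end{Def}

\begin{Ex}
{\rm If $X$ contains no rational curve, $\gamma=0$ is admissible and $u=K_X$. If $L$ is any ample line bundle, $\gamma=2nL$ is admissible. So is $2n\gamma_0$, for every K\"ahler class $\gamma_0$ in which all curves have area at least $1$.}
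\end{Ex}

An admissible class $\gamma$ is fixed from now on.

\begin{The}\label{t:main}{\bf (Main theorem)}
Let $T$ be a closed positive $(1,1)$-current in a class $\alpha\in H^{1,1}(X,\mathbb R)$, and let $c>0$. For every $\varepsilon>0$ there is a K\"ahler current with analytic singularities
$$T_{c,\varepsilon}\in\alpha+c\,(K_X+\gamma)+\varepsilon\{\omega\}$$
such that:

\noindent (a) $T_{c,\varepsilon}$ is smooth outside $V(\cI(T/c))$;

\noindent (b) $\nu_E(T)-(c+\varepsilon)\,a(E)\leq\nu_E(T_{c,\varepsilon})\leq\nu_E(T)$ for every divisor $E$ over $X$.
\end{The}

\noindent{\bf Explanations.} (a) By Skoda's lemma, $V(\cI(T/c))$ lies in the set of points where the Lelong number of $T$ is at least $c$. This larger set is the singular set in Demailly's theorem. In return, the Lelong number along a subvariety of codimension $p$ may drop here by $pc$, against $c$ in [Dem92].

(b) Neither $K_X$ nor $\gamma$ can be left out. Let $C$ be a smooth rational curve on a surface, and take $T=t[C]$ with $t<c$. Then $\cI(T/c)$ is trivial, so any class $u$ for which the theorem holds makes $t\{C\}+cu$ nef. Letting $t\to c$ gives $u\cdot C\geq -C^2=K_X\cdot C+2$.

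(c) When $\cI(T/c)$ is trivial, the statement is a form of the cone theorem. For divisors on projective manifolds, nefness away from the non-klt locus follows from the cone theorem of Ambro and Fujino ([Amb03], [Fuj11]). What is added here is the treatment of arbitrary currents in transcendental classes, together with a two-sided control of the singularities that remain. The applications rest on this control.

\vspace{2ex}

The first application concerns extension. For an integer $m\geq1$, let $\cI_m(T)$ be the ideal of germs $f$ such that $|f|^{2/m}e^{-\varphi}$ is locally integrable. It has the same zero set as $\cI(T)$, whatever $m$ is.

\begin{The}\label{t:van}
Let $G$ be a line bundle on $X$ with $c_1(G)=m\alpha+(m-1)\gamma$, and let $T$ be a K\"ahler current in $\alpha$, with arbitrary singularities. Then $\cI_m(T)$ is coherent and
$$H^q\big(X,K_X^m\otimes G\otimes\cI_m(T)\big)=0,\qquad q\geq1.$$
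In particular, every section of $K_X^m\otimes G\otimes\cO_X/\cI_m(T)$ extends to $X$.
\end{The}

For $m=1$ this is Nadel's theorem. For $m\geq2$, Nadel's theorem applies to the ideal $\cI(mT)$, whose zero set grows with $m$. Theorem \ref{t:van} disregards these additional poles. It is related to the effective vanishing theorem of Popa and Schnell ([PS14]), which uses a globally generated polarization.

\begin{Cor}\label{c:jets}
In the setting of theorem \ref{t:van}, let $Z\subset X$ be a submanifold of codimension $r$, and let $k\geq0$. Assume that near each point of $Z$ one has $Z=\{z_1=\dots=z_r=0\}$ and
$$\varphi=\Big(r+\frac km\Big)\log\big(|z_1|^2+\dots+|z_r|^2\big)+\psi+O(1),$$
where $\psi$ is plurisubharmonic and $e^{-\psi}$ is locally integrable on $Z$. Then every transversal $k$-jet $f\in H^0(X,K_X^m\otimes G\otimes\cO_X/\cI_Z^{k+1})$ is the jet of a global section of $K_X^m\otimes G$.
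\end{Cor}

The second application is a self-intersection inequality. For an irreducible subvariety $Z$ of codimension $p$, let $\lambda_Z(T)$ be the supremum of $\nu_E(T)/a(E)$ over the divisors $E$ with centre $Z$. Thus $p\,\lambda_Z(T)$ is at least the generic Lelong number of $T$ along $Z$. We write $T_{ac}$ for the absolutely continuous part of $T$.

\begin{The}\label{t:self}
Let $T\in\alpha$ be a closed positive current, $c>0$ and $1\leq p\leq n$. Let $B$ be a nef class such that $B-\alpha-cu$ is pseudoeffective, and let $\theta\geq0$ be a smooth closed $(1,1)$-form such that $cu-\{\theta\}$ is nef. Then
$$\sum_Z p^p\big(\lambda_Z(T)-c\big)_+^p\int_Z\omega^{n-p}+\int_X(T_{ac}+\theta)^p\wedge\omega^{n-p}\ \leq\ B^p\cdot\{\omega\}^{n-p},$$
where $Z$ runs over the irreducible components of codimension $p$ of $V(\cI(T/c))$.
\end{The}

The class $u$ is nef (see theorem \ref{t:cone}). So one may always take $\theta=0$, and one may take $B=\alpha+cu$ if $\alpha$ is nef.

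The case where the subvariety is a point deserves a separate statement. A transcendental class has no sections, and the generation of jets at $x$ is replaced by the Seshadri constant
$$\varepsilon(A,x)=\sup\{s\geq0\,;\ \sigma^\star A-s\{E_x\}\ \mbox{is nef}\},$$
where $\sigma$ is the blow-up of $x$ and $E_x$ is its exceptional divisor.

\begin{The}\label{t:sesh}
Let $A$ be a K\"ahler class such that $A-u$ is nef. Let $x_1,\dots,x_l\in X$ be distinct points and $s_1,\dots,s_l>0$. Assume that
$$A^{\dim Z}\cdot Z\ \geq\ 4^n\sum_i(n+2s_i)^n$$
for every irreducible subvariety $Z$ of positive dimension through one of the $x_i$, including $X$. Then $\sigma^\star A-\sum s_i\{E_{x_i}\}$ is nef on the blow-up $\sigma$ of these points.
\end{The}

\begin{Cor}\label{c:fuj}
Let $\gamma_0$ be a K\"ahler class such that $\gamma_0^{\dim Z}\cdot Z\geq1$ for every irreducible subvariety $Z$ of positive dimension. Then, for every $s>0$ and every $x\in X$,
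$$\varepsilon(K_X+m\gamma_0,\,x)\geq s\qquad\mbox{as soon as}\qquad m\geq2n+(4n+8s)^n.$$
\end{Cor}

This is the transcendental counterpart of the effective theorem of [Dem93], and we follow the strategy of that paper once the main theorem is available.

Let us say what is {\it not} achieved. The central question of the subject is whether $K_X+mL$ generates $k$-jets for all ample line bundles $L$, with $m$ depending only on $n$ and $k$. For $k=0$, a linear bound is proved in [Han26] and Fujita's sharp bound in [OAI26]. For $k=1$ the question is a weak form of Fujita's very ampleness conjecture, and we do not settle it: the main theorem always spends some additional multiple of $K_X$. Also, for line bundles and $s=1$, the bounds just quoted are far better than that of corollary \ref{c:fuj}.

The paper is organized as follows. Section \ref{s:ingr} collects the results that we use. The deepest are the relative minimal model program and the K\"ahler cone theorem. In section \ref{s:main} we prove the main theorem. The idea is to truncate the poles of $T$ at the level of integrability on a resolution, and to pass to a model on which the truncated adjoint class is nef over $X$. This is a variant of the log canonical modification of Odaka and Xu ([OX12]). On this model only rational curves that are not contracted over $X$ can obstruct nefness, and $\gamma$ takes care of them. Sections \ref{s:van}, \ref{s:self} and \ref{s:sesh} contain the three applications.

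\subsection{Ingredients}\label{s:ingr}

We begin with analytic facts. By Skoda's lemma,
\begin{equation}\label{e:skoda}
\nu_E(T)\leq a(E)\,\nu(T,x)\qquad\mbox{for every $x$ in the centre of $E$.}
\end{equation}
A nef and big class contains a closed positive current all of whose Lelong numbers vanish ([Bou04], \S3). The product of $n-1$ nef classes with a pseudoeffective class is nonnegative. We use this last fact constantly and without mention.

\begin{The}\label{t:dem}{\rm ([Dem92], \S3.)}
Let $T\in\alpha$ be a closed positive current. There are closed currents $T_k\in\alpha$ with $T_k\geq-\varepsilon_k\omega$, $\varepsilon_k\to0$, which have the singularities of $\cI(kT)^{1/k}$ and are smooth outside $V(\cI(kT))$. For every divisor $E$ over $X$,
$$\nu_E(T)-a(E)/k\leq\nu_E(T_k)\leq\nu_E(T).$$
\end{The}

\begin{The}\label{t:val}{\rm ([BFJ08] and strong openness [GZ15].)}
Let $\varphi$ be plurisubharmonic and $f\neq0$ holomorphic near $x$. Then $|f|^2e^{-\varphi}$ is integrable near $x$ if and only if there is $\delta>0$ such that
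$\nu_E(dd^c\varphi)\leq\ord_Ef+(1-\delta)\,a(E)$
for all $E$ whose centre meets some fixed neighbourhood of $x$.
\end{The}

\begin{Lem}\label{l:paun}{\rm ([Pau98], [DP04], \S3.)}
Let $\xi=Q+\{R\}$ on a compact K\"ahler manifold, where $Q$ is nef and $R$ is an effective real divisor with smooth components. If $\xi$ is nef on every component of $R$, then $\xi$ is nef.
\end{Lem}

From birational geometry we need the negativity lemma: if $g$ is a projective bimeromorphic morphism of normal spaces, $-R$ is $g$-nef and $g_\star R\geq0$, then $R\geq0$. We also need the next two theorems.

\begin{The}\label{t:mmp}{\rm ([DHP24], theorem 1.4; see also [Fuj22].)}
Let $\pi:Y\to X$ be a composition of blow-ups with smooth centres. Let $\Delta$ be a $\Q$-divisor on $Y$ with simple normal crossings and coefficients in $[0,1)$, and let $H$ be a $\pi$-ample $\Q$-divisor. There are a normal $\Q$-factorial compact K\"ahler space $X'$, a projective morphism $f:X'\to X$, and a bimeromorphic map $Y\dashrightarrow X'$ over $X$ which extracts no divisor, with the following properties. If $\Delta',H'$ are the transforms of $\Delta,H$, then $K_{X'}+\Delta'+H'$ is $f$-semiample locally over $X$. On a common resolution $\rho:Y'\to Y$, $q:Y'\to X'$ one has
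$$\rho^\star(K_Y+\Delta+H)=q^\star(K_{X'}+\Delta'+H')+R,$$
with $R$ effective and $q$-exceptional.
\end{The}

Here $X'$ is obtained by running the $(K_Y+\Delta)$-program over $X$ with scaling of $H$, and stopping when the scaling parameter becomes at most $1$. Semiampleness comes from the relative base point free theorem ([Nak87]).

Let $\overline{NA}$ denote the closed cone generated by the classes of closed positive currents of bidimension $(1,1)$. On a compact K\"ahler manifold its dual is the nef cone ([DP04]).

\begin{The}\label{t:cone}{\rm (Cone theorem; [HP24], theorem 0.5, and [Ou25].)}
Let $X'$ be a normal $\Q$-factorial compact K\"ahler space of dimension $n$, and let $\xi\in H^{1,1}_{BC}(X')$ be the adjoint class of a generalized klt pair. This means that on some resolution $q:Y'\to X'$,
$$q^\star\xi=K_{Y'}+\{\Delta''\}+\{\beta''\},$$
where $\beta''$ is a closed positive current with nef class, and $\Delta''$ has simple normal crossings, coefficients $<1$ and $q_\star\Delta''\geq0$. Then there are at most countably many rational curves $\Gamma_i$, with $-2n\leq\xi\cdot\Gamma_i<0$, such that
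$$\overline{NA}(X')=\overline{NA}(X')_{\xi\geq0}+\sum_i\mathbb R_+[\Gamma_i].$$
\end{The}

In [HP24] this is proved under the assumption that a compact K\"ahler manifold whose canonical class is not pseudoeffective is uniruled. That assumption is the main theorem of [Ou25]. Taking $X'=X$ and $\xi=K_X$, we see that $u$ is nef.

Finally, let $\mathfrak a$ be an ideal of finite colength in $\cO_{\C^p,0}$, with multiplicity $e(\mathfrak a)$. If $\mathfrak a$ pulls back to $\cO(-F)$ on a resolution, then ([Ram73], [dFEM04])
\begin{equation}\label{e:dfem}
(-F)^{p-1}\cdot F=e(\mathfrak a)\geq p^p/\lct(\mathfrak a)^p.
\end{equation}

\subsection{Proof of theorem \ref{t:main}}\label{s:main}

\noindent{\bf Reduction to divisors.} A {\it decomposition} of a class $\alpha$ is an equality
$$\pi^\star\alpha=\beta+\{D\},\qquad D=\sum d_EE,$$
where $\pi:Y\to X$ is a composition of blow-ups with smooth centres, $\beta$ is a K\"ahler class, and $D$ is an effective $\Q$-divisor with simple normal crossings whose support contains the exceptional locus. Note that $-D$ is $\pi$-ample. For any divisor $E$ over $X$, we write $\ord_ED$ for the order along $E$ of the pull-back of $D$. For $c>0$ we set
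$$\Sigma_c(D):=\bigcup_{d_E\geq c\,a(E)}\pi(E).$$

\begin{Lem}\label{l:dec}
Let $T\in\alpha$ be a closed positive current and $\varepsilon>0$. The class $\alpha+\varepsilon\{\omega\}$ has a decomposition such that, for every divisor $E$ over $X$,
$$\nu_E(T)-\varepsilon\,a(E)\leq\ord_ED\leq\nu_E(T).$$
In particular, $\Sigma_c(D)\subset V(\cI(T/c))$ for all $c>0$.
\end{Lem}

\pf Let $\pi$ be a log resolution of $\cI(kT)$ which is an isomorphism outside its zero set, and let $kD_0$ be the divisor of this ideal on $Y$. By theorem \ref{t:dem}, the class $\beta_0=\pi^\star(\alpha+\varepsilon_k\{\omega\})-\{D_0\}$ contains a positive current with bounded potentials, so it is nef. Choose an effective exceptional divisor $P$ with $-P$ ample over $X$. Its support lies in that of $D_0$. Choose also $C$ such that $\alpha+C\{\omega\}$ is K\"ahler.

For rational $0<\tau'\ll\tau\ll1$ put $D=(1-\tau)D_0+\tau'P$. Then $D\leq D_0$, and $\pi^\star(\alpha+\varepsilon\{\omega\})-\{D\}$ equals
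$$(1-\tau)\beta_0+\tau\,\pi^\star(\alpha+C\{\omega\})+\Big(\big(\varepsilon-(1-\tau)\varepsilon_k-\tau C\big)\pi^\star\{\omega\}-\tau'\{P\}\Big).$$
This class is K\"ahler if $k$ is large and $\tau,\tau'$ are small. By (\ref{e:skoda}),
$$\ord_ED\geq\nu_E(T)-\big(\tau\max_X\nu(T,\cdot)+1/k\big)\,a(E),$$
which gives the required lower bound. Finally, if $\nu_E(T)\geq c\,a(E)$, then $e^{-\varphi/c}$ is nowhere integrable along the centre of $E$. \epf

All the results of the paper rest on the following statement.

\begin{Prop}\label{p:key}
Let $\pi^\star\alpha=\beta+\{D\}$ be a decomposition, let $c>0$ be rational, and let $\eta>0$ be rational and small enough. Put
$$F:=\sum_{d_E\geq c\,a(E)}\big(d_E-c\,a(E)+\eta\big)E.$$
There are a projective modification $\rho:Y'\to Y$, with $Y'$ smooth, and an effective $\Q$-divisor $N$ on $Y'$ with the following properties, where $\mu=\pi\circ\rho$.

\noindent (i) The class $Q:=\mu^\star(\alpha+cu)-\{N\}$ is nef.

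\noindent (ii) The divisor $-N$ is $\mu$-semiample, locally over $X$.

\noindent (iii) $\ord_EN\geq\ord_ED-c\,a(E)$ for every divisor $E$ over $X$.

\noindent (iv) Let $U\subset X$ be open, and let $N'$ be a $\Q$-divisor on a projective modification of $\mu^{-1}(U)$. If $-N'$ is nef over $U$ and $N'$ dominates the pull-back of $F$, then $N'$ dominates the pull-back of $N$.

\noindent (v) $N\leq\rho^\star D$ and $\mu(\Supp N)\subset\Sigma_c(D)$.
\end{Prop}

These properties persist when $Y'$ is blown up further. We shall therefore assume that all the divisors we consider on $Y'$ have simple normal crossings.

\vspace{2ex}

\pf {\bf Truncation of the poles.} Take $\eta\leq c$ so small that $\eta\leq c\,a(E)-d_E$ for every component $E$ of $D$ with $d_E<c\,a(E)$. Let $\Delta$ be supported on $D$, with coefficient
$$\min\Big\{\max\big\{d_E/c-a(E)+1,\ 0\big\},\ 1-\eta/c\Big\}$$
along $E$. These coefficients lie in $[0,1)$. Set
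$$G:=D-c\,(K_{Y/X}+\Delta).$$
Along a component with $d_E\geq c\,a(E)$, the coefficient of $G$ is that of $F$. Along any other component it is $\min\{d_E-c\,a(E)+c,\,0\}$, which vanishes if $E$ is not exceptional. Hence
\begin{equation}\label{e:G}
G\leq F\leq D,\qquad\pi_\star G\geq0.
\end{equation}
With $H=-D/c$, which is $\pi$-ample, we have
\begin{equation}\label{e:adj}
K_Y+\Delta+H=\pi^\star K_X-G/c,\qquad K_Y+\{\Delta\}+\beta/c=\pi^\star(K_X+\alpha/c)-\{G\}/c.
\end{equation}

\noindent{\bf The relative model.} Apply theorem \ref{t:mmp} to $(Y,\Delta)$ and $H$. Let $G'$ be the transform of $G$ on $X'$, and define
$$N:=q^\star G'=\rho^\star G+cR.$$
The second equality is the first identity of (\ref{e:adj}) combined with theorem \ref{t:mmp}. The divisor $-G'$ is $f$-semiample, which gives (ii). By (\ref{e:G}) we have $\mu_\star N\geq0$, so $N\geq0$ by the negativity lemma.

Let $E$ be a divisor over $X$, and let $a_Y(E)$ be its log discrepancy over $Y$. Then $a(E)=a_Y(E)+\ord_EK_{Y/X}$. Moreover $a_Y(E)>\ord_E\Delta$, because $(Y,\Delta)$ is klt. Therefore
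$$\ord_EN\geq\ord_EG=\ord_ED-c\,a(E)+c\,\big(a_Y(E)-\ord_E\Delta\big),$$
and (iii) follows.

To prove (iv), we may blow up over $U$ and assume that $N'$ lives on $Y'$. The divisor $N'-N=(N'-\rho^\star G)-cR$ has effective image under $q$, since $G\leq F$ and $R$ is $q$-exceptional. Its opposite is $q$-nef, since $N$ is pulled back by $q$ and $-N'$ is nef over $U$. The negativity lemma gives $N'\geq N$.

Property (v) consists of two cases of (iv). Take first $U=X$ and $N'=\rho^\star D$, then $U=X\setminus\Sigma_c(D)$ and $N'=0$.

\vspace{1ex}

\noindent{\bf Global positivity.} Consider on $X'$ the class
$$\xi:=f^\star(K_X+\alpha/c)-\{G'\}/c.$$
Define $\Delta''$ by $K_{Y'}+\Delta''=\rho^\star(K_Y+\Delta)-R$. The second identity of (\ref{e:adj}) gives
$$q^\star\xi=K_{Y'}+\{\Delta''\}+\rho^\star\beta/c.$$
The coefficients of $\Delta''$ are $<1$, because $(Y,\Delta)$ is klt and $R\geq0$. We have $q_\star\Delta''=\Delta'\geq0$, because $Y\dashrightarrow X'$ extracts no divisor. The class $\rho^\star\beta$ contains a smooth semipositive form. So theorem \ref{t:cone} applies to $\xi$.

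Let $\Gamma_i$ be one of the curves that it provides. The class $\xi$ is $f$-nef and $\xi\cdot\Gamma_i<0$, so $\Gamma_i$ is not contracted by $f$. Its image is thus a rational curve of $X$, and
$$(\xi+f^\star\gamma)\cdot\Gamma_i\geq-2n+2n=0.$$
Since $\gamma$ is nef, $\xi+f^\star\gamma$ is also nonnegative on $\overline{NA}(X')_{\xi\geq0}$. It is therefore nonnegative on $\overline{NA}(X')$, and its pull-back is nonnegative on $\overline{NA}(Y')$. Hence $Q=c\,q^\star(\xi+f^\star\gamma)$ is nef. This proves (i). \epf

\noindent{\bf Return to currents.} We can now prove theorem \ref{t:main}. Let $\delta>0$ be small, and let $c'\in[c,c+\delta]$ be rational. Apply lemma \ref{l:dec} with $\delta$ in place of $\varepsilon$, and then proposition \ref{p:key} to the resulting decomposition and to $c'$.

The class $Q+\delta\mu^\star\{\omega\}$ is nef and big, so it contains a closed positive current $S_0$ without Lelong numbers. By (\ref{e:skoda}), $\nu_E(S_0)=0$ for every $E$. The current $S_0+[N]$ lies in a class pulled back from $X$. Its potential descends to $X$, so it is the pull-back of a closed positive current
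$$S\in\alpha+c'u+2\delta\{\omega\},\qquad\mbox{with}\quad\nu_E(S)=\ord_EN\quad\mbox{for all }E.$$
By (iii), (v) and lemma \ref{l:dec},
$$\nu_E(T)-(c+2\delta)\,a(E)\leq\nu_E(S)\leq\nu_E(T),$$
and the Lelong numbers of $S$ vanish outside $V(\cI(T/c))$. By Skoda's lemma, all the ideals $\cI(kS)$ are trivial outside this set.

Let $S_k$ be given by theorem \ref{t:dem}. We let $T_{c,\varepsilon}$ be the sum of $S_k$ and of a smooth form in the class $(\varepsilon-2\delta)\{\omega\}-(c'-c)u$. For $\delta$ small, this form can be taken $\geq\varepsilon\omega/2$. For $k$ large, $T_{c,\varepsilon}$ is then a K\"ahler current satisfying (a) and (b). \hfill$\Box$

\subsection{Proof of theorem \ref{t:van}}\label{s:van}

We first replace $T$ by a divisor which defines the same ideal. Apply theorem \ref{t:val} to the weight $\varphi+(1-\frac1m)\log|f|^2$. It shows that $f\in\cI_m(T)_x$ if and only if, for some $\delta_f>0$,
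\begin{equation}\label{e:crit}
\nu_E(T)\leq\tfrac1m\ord_Ef+(1-\delta_f)\,a(E)
\end{equation}
for all $E$ whose centre meets some neighbourhood of $x$. Given a decomposition, define the coherent ideal
$$\mathfrak b(D):=\pi_\star\cO_Y\Big(-\sum e_EE\Big),\qquad e_E:=\max\big\{0,\ \lfloor m(d_E-a(E))\rfloor+1\big\}.$$
It consists of the germs $f$ such that $\frac1m\ord_Ef+a(E)>d_E$ along the components of $D$. For such an $f$, the divisor $D-K_{Y/X}-\frac1m\mathrm{div}\,\pi^\star f$ is dominated by a boundary supported on $D$ with coefficients $<1$. As $D$ has normal crossings, there is $\delta'>0$ such that
\begin{equation}\label{e:margin}
\ord_ED\leq\tfrac1m\ord_Ef+(1-\delta')\,a(E)
\end{equation}
for all $E$ whose centre meets the domain of $f$.

\begin{Lem}\label{l:equi}
The class $\alpha$ has a decomposition such that $\mathfrak b(D)=\cI_m(T)$.
\end{Lem}

\pf Let $\theta_0$ be a smooth form in $\alpha$. Since $T$ is a K\"ahler current, $(1+\delta)T-\delta\theta_0-\frac\delta2\omega$ is positive for small $\delta>0$. Lemma \ref{l:dec}, applied to it with $\varepsilon=\delta/2$, yields a decomposition of $\alpha$ whose divisor $D_\delta$ satisfies
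$$(1+\delta)\,\nu_E(T)-\tfrac\delta2\,a(E)\leq\ord_ED_\delta\leq(1+\delta)\,\nu_E(T).$$
For each $E$, either $\nu_E(T)\leq a(E)/2$ or $\nu_E(T)\leq\ord_ED_\delta$. So (\ref{e:margin}) implies (\ref{e:crit}), that is, $\mathfrak b(D_\delta)\subset\cI_m(T)$.

Conversely, $\ord_ED_\delta\leq\nu_E(T)+C\delta\,a(E)$ by (\ref{e:skoda}). Thus a function satisfying (\ref{e:crit}) on an open set is a section of $\mathfrak b(D_\delta)$ on that set for all small $\delta$. It follows that $\cI_m(T)$ is the sum of the coherent ideals $\mathfrak b(D_{1/j})$, $j\gg0$, and so it is coherent. Taking finitely many generators on a finite covering, we get $\cI_m(T)=\mathfrak b(D_\delta)$ for small $\delta$. \epf

Fix such a decomposition and write $\mathfrak b=\mathfrak b(D)$. Apply proposition \ref{p:key} with $c=1$, choosing $\eta$ so small that $F\leq\frac1m\sum e_EE$. We may assume that $\mathfrak b$ pulls back to an invertible ideal $\cO_{Y'}(-M)$. Then $-M$ is $\mu$-nef and $M/m\geq\rho^\star F$. Property (iv) gives
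\begin{equation}\label{e:Nb}
N\leq M/m.
\end{equation}
Consider the multiplier ideal
$$\cJ:=\mu_\star\cO_{Y'}\big(K_{Y'/X}-\lfloor\rho^\star D+(m-1)N\rfloor\big).$$
A germ $f$ belongs to it if and only if $\ord_Ef+a(E)>\ord_ED+(m-1)\ord_EN$ for all prime divisors $E$ on $Y'$.

We claim that $\cJ=\mathfrak b$. (This is the valuative form of the H\"older argument of Berndtsson and P\u aun [BP12].) If $f\in\cJ$, then (iii) gives $\ord_Ef>m\,(\ord_ED-a(E))$, so $f\in\mathfrak b$. If $f\in\mathfrak b$, then $\ord_EN\leq\frac1m\ord_Ef$ by (\ref{e:Nb}). Hence, by (\ref{e:margin}),
$$\ord_Ef+a(E)-\ord_ED-(m-1)\ord_EN\geq\tfrac1m\ord_Ef+a(E)-\ord_ED>0,$$
so $f\in\cJ$.

The line bundle $G_1=K_X^{m-1}\otimes G$ has first Chern class $\alpha+(m-1)(\alpha+u)$. Therefore
$$\mu^\star G_1-\{\rho^\star D+(m-1)N\}=\rho^\star\beta+(m-1)Q$$
is nef and big. In particular $G_1$ is big, so the K\"ahler manifold $X$ is projective. The Kawamata--Viehweg theorem on $Y'$ and its relative version over $X$ ([Laz04], \S9.4) give $H^q(X,K_X\otimes G_1\otimes\cJ)=0$ for $q\geq1$. This proves theorem \ref{t:van}. \epf

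\noindent{\it Proof of corollary \ref{c:jets}.} It is enough to see that $\cI_m(T)=\cI_Z^{k+1}$ in a neighbourhood of $Z$, for then $\cO_X/\cI_Z^{k+1}$ is a direct summand of $\cO_X/\cI_m(T)$.

Write $z'=(z_1,\dots,z_r)$. Since $\psi$ is bounded above, a germ of $\cI_m(T)$ must vanish to order $>k$ along $Z$. Conversely, extend the function $1$ locally from $Z$ by the Ohsawa--Takegoshi--Manivel theorem. This shows that $e^{-\psi}|z'|^{-2r}(\log|z'|)^{-2}$ is integrable near each point of $Z$. If $f\in\cI_Z^{k+1}$, then
$$|f|^{2/m}e^{-\varphi}\leq C\,e^{-\psi}|z'|^{-2r+2/m},$$
which is therefore integrable. \hfill$\Box$

\subsection{The self-intersection inequality}\label{s:self}

For a decomposition and an irreducible subvariety $Z$, let $\lambda_Z(D)$ be the supremum of $\ord_ED/a(E)$ over the divisors $E$ with centre $Z$. We omit pull-backs in intersection products.

\begin{Lem}\label{l:local}
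In the setting of proposition \ref{p:key}, let $1\leq p\leq n$, and let $Z$ run over the components of codimension $p$ of $\Sigma_c(D)$. Then
$$\sum_Zp^p\big(\lambda_Z(D)-c\big)^p\int_Z\omega^{n-p}\ \leq\ Q^{p-1}\cdot N\cdot\{\omega\}^{n-p}.$$
\end{Lem}

\pf Since $Q$ is nef, every component of $N$ contributes nonnegatively to the right-hand side. Fix $Z$, and let $N_Z$ be the part of $N$ made of the components with image $Z$. It is enough to bound the contribution of $N_Z$ by the term of $Z$. We may assume $\lambda_Z(D)>c$.

Let $z$ be a general point of $Z$. By (v), we have $N=N_Z$ over a neighbourhood of $z$. The class $Q$ restricts to $-N$ on the fibres of $\mu$. Integrating along the fibres of $N_Z\to Z$, we get
$$Q^{p-1}\cdot N_Z\cdot\{\omega\}^{n-p}=e\int_Z\omega^{n-p},\qquad e:=(-N)^{p-1}\cdot N_{|\mu^{-1}(W)},$$
where $W$ is a general smooth germ of dimension $p$ transversal to $Z$ at $z$.

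By (ii), there are an integer $k>0$ and an ideal $\mathfrak a$ near $z$ which pulls back to $\cO(-kN)$. Its restriction to $W$ has finite colength. The log canonical threshold does not increase under restriction ([DK01]), so (\ref{e:dfem}) gives
$$k^pe=e(\mathfrak a_{|W})\geq p^p/\lct_z(\mathfrak a)^p.$$
For every $E$ with centre $Z$, property (iii) gives
$$1/\lct_z(\mathfrak a)\geq k\,\ord_EN/a(E)\geq k\,\big(\ord_ED/a(E)-c\big).$$
Hence $e\geq p^p(\lambda_Z(D)-c)^p$. \epf

\noindent{\it Proof of theorem \ref{t:self}.} Take the decomposition of $\alpha+\varepsilon\{\omega\}$ given by lemma \ref{l:dec}. Apply proposition \ref{p:key} with a rational $c'\in[c,c+\varepsilon]$ so close to $c$ that $\varepsilon\{\omega\}-(c'-c)u$ is K\"ahler.

Let $Z$ be a component of $V(\cI(T/c))$ with $\lambda_Z(T)>c$. We have $\lambda_Z(D)\geq\lambda_Z(T)-\varepsilon$, which is $>c'$ for small $\varepsilon$. By (iii) and (v), $Z\subset\Sigma_{c'}(D)\subset V(\cI(T/c))$. So $Z$ is a component of $\Sigma_{c'}(D)$.

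The class $B_\varepsilon=B+2\varepsilon\{\omega\}$ is nef, and $\mu^\star B_\varepsilon-Q-\{N\}$ is pseudoeffective. Therefore
$$Q^{p-1}\cdot N\cdot\{\omega\}^{n-p}+Q^p\cdot\{\omega\}^{n-p}\leq Q^{p-1}\cdot B_\varepsilon\cdot\{\omega\}^{n-p}\leq B_\varepsilon^p\cdot\{\omega\}^{n-p}.$$
The first term on the left is bounded below by lemma \ref{l:local}. For the second, note that
$$Q-(\beta+\{\theta\})=\{\rho^\star D-N\}+(c'u-\{\theta\})$$
is pseudoeffective by (v). So $Q^p\cdot\{\omega\}^{n-p}\geq(\beta+\{\theta\})^p\cdot\{\omega\}^{n-p}$.

The K\"ahler class $\beta+\pi^\star\{\theta\}$ contains the positive current $S=\pi^\star(T+\varepsilon\omega+\theta)-[D]$. For a positive current in a K\"ahler class one has
$$\int_YS_{ac}^p\wedge\pi^\star\omega^{n-p}\leq\{S\}^p\cdot\{\omega\}^{n-p}.$$
Indeed, this is clear on a resolution when $S$ has analytic singularities. The general case follows from Fatou's lemma and the approximation theorem 2.4 of [Bou02], in which the absolutely continuous parts converge almost everywhere. Since $S_{ac}\geq\pi^\star(T_{ac}+\theta)$, it remains to let $\varepsilon\to0$. \hfill$\Box$

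\subsection{The case of finitely many points}\label{s:sesh}

We prove theorem \ref{t:sesh}. Put
$$t_i=n+2s_i,\qquad v=\sum t_i^n,\qquad V=A^n>v,$$
and take $\omega$ in the class $A$. The first step is Demailly's mass concentration ([Dem93], \S6), which we recall in the form needed.

\begin{Lem}\label{l:mass}
For every $\varepsilon>0$, the class $A$ has a decomposition such that $\ord_{E_{x_i}}D\geq t_i$ for all $i$ and $\beta^n\geq V-v-\varepsilon$.
\end{Lem}

\pf In disjoint coordinate balls centred at the $x_i$, let $\psi_\tau=\log(|z|^2+\tau^2)$, and let $0\leq\chi_i\leq1$ be cut-off functions equal to $1$ near $x_i$. The measure $\sum\chi_it_i^n(dd^c\psi_\tau)^n$ has mass at most $v$. By Yau's theorem we can solve
$$(\omega+dd^c\varphi_\tau)^n=\sum\chi_it_i^n(dd^c\psi_\tau)^n+b_\tau\,\omega^n,\qquad\sup\varphi_\tau=0,$$
with a constant $b_\tau\geq1-v/V$. The comparison principle on a fixed small ball gives $\varphi_\tau\leq t_i\psi_\tau+C$ near $x_i$, with $C$ independent of $\tau$.

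Let $T$ be a weak limit of $\omega+dd^c\varphi_\tau$ as $\tau\to0$. Then $\nu(T,x_i)\geq t_i$. By the concavity of $\det^{1/n}$, we also have $T_{ac}^n\geq(1-v/V)\,\omega^n$. Hence the class $\sigma^\star A-\sum t_i\{E_{x_i}\}$ has volume at least $V-v>0$, in the sense of [Bou02].

By theorems 1.2 and 1.4 of that paper, this class is big, and on a modification it is the sum of an effective real divisor and a K\"ahler class of volume $>V-v-\varepsilon/2$. We resolve singularities, perturb by a small exceptional divisor, and raise the coefficients slightly to make them rational. This gives the required decomposition. \epf

Fix this decomposition, with $\varepsilon$ so small that $e\,(v+\varepsilon)<4v$.

\vspace{2ex}

\noindent{\bf A bound for the components.} Let $0<c\leq1$ be rational, and let $Z$ be a component of $\Sigma_c(D)$ of codimension $p$ and dimension $d=n-p$. The classes $A+cu$, $Q$ and $\beta+cu$ are nef. The differences $(A+cu)-Q=\{N\}$ and $Q-(\beta+cu)=\{\rho^\star D-N\}$ are effective. So lemma \ref{l:local} gives
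$$p^p\big(\lambda_Z(D)-c\big)^p\,A^d\cdot Z\ \leq\ \big((A+cu)^p-(\beta+cu)^p\big)\cdot A^d.$$
The right-hand side equals $D\cdot A^d\cdot\sum_{j<p}(A+cu)^j(\beta+cu)^{p-1-j}$. It can only increase when $u$ is replaced by $A$, because $A-u$ is nef. It is therefore at most
$$\big((A+cA)^p-(\beta+cA)^p\big)\cdot A^d=\sum_{j=0}^p\binom pjc^{p-j}\big(A^n-\beta^j\cdot A^{n-j}\big).$$
As $\beta^j\cdot A^{n-j}\geq\beta^n$, we obtain
\begin{equation}\label{e:bound}
p^p\big(\lambda_Z(D)-c\big)^p\,A^d\cdot Z\leq2^p\,(v+\varepsilon).
\end{equation}

\noindent{\bf Isolating the points.} Let $c_j=\frac12+\frac j{2n}$ for $0\leq j\leq n-1$. Let $\delta_j$ be the largest dimension of a component of $\Sigma_{c_j}(D)$ through one of the $x_i$. Such components exist, since $t_i>n=a(E_{x_i})$, by (iii) and (v). We have $n-1\geq\delta_0\geq\dots\geq\delta_{n-1}$.

Suppose that $\delta_{n-1}\geq1$. Then $\delta_j=\delta_{j+1}=d\geq1$ for some $j$. Take a $d$-dimensional component $Z$ of $\Sigma_{c_{j+1}}(D)$ through some $x_i$. It is also a component of $\Sigma_{c_j}(D)$, and $\lambda_Z(D)-c_j\geq1/2n$. Now $p\log(n/p)\leq n-p=d$, so (\ref{e:bound}) with $c=c_j$ yields
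$$A^d\cdot Z\leq4^p(n/p)^p(v+\varepsilon)\leq4^n(e/4)^d(v+\varepsilon)<4^nv.$$
This contradicts the hypothesis. Hence, for $c=c_{n-1}<1$, every $x_i$ is an isolated point of $\Sigma_c(D)$.

\vspace{2ex}

\noindent{\bf End of the proof.} Take $N$ and $Q$ for this value of $c$, with $Y'$ dominating the blow-up $\sigma$ of the points. Let $P$ be the pull-back of $\sum2s_iE_{x_i}$ to $Y'$. By (iii), $\ord_{E_{x_i}}N\geq t_i-cn\geq2s_i$. The negativity lemma over the blow-up then gives $N\geq P$. Consider
$$\xi:=\mu^\star(A+cu)-\{P\}=Q+\{N-P\}.$$
By (v), a component of $N$ either maps to some $x_i$ or has an image containing none of these points. In the first case, $\xi$ restricts on it to a pull-back of $2s_i\,\cO_{\mathbb P^{n-1}}(1)$. In the second case, $\xi$ restricts to a pull-back of $A+cu$. Both are nef, so $\xi$ is nef by lemma \ref{l:paun}.

Adding the nef class $A-cu=(A-u)+(1-c)u$, we find that $2\mu^\star A-\{P\}$ is nef. Nefness descends to the blow-up, and theorem \ref{t:sesh} is proved. \epf

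\noindent{\it Proof of corollary \ref{c:fuj}.} Take $\gamma=2n\gamma_0$ and $A=K_X+m\gamma_0=u+(m-2n)\gamma_0$. Since $u$ is nef, every $Z$ of dimension $d\geq1$ satisfies
$$A^d\cdot Z\geq(m-2n)^d\geq4^n(n+2s)^n.$$
So theorem \ref{t:sesh} applies. \epf

For $n=2$, the growth $s^n$ in corollary \ref{c:fuj} is optimal, as Miranda's example shows ([Laz04], \S5.2). Take an irreducible plane curve $\Gamma$ of degree $b\geq3$ with a point $x$ of multiplicity $b-1$. The reducible curves of degree $b$ form a set of codimension at least $2$, so a general pencil through $\Gamma$ has only irreducible members. Blow up its base points, and let $E$ be one of the exceptional curves. Then $L=2\Gamma+E$ is ample, $L\cdot\Gamma=1$ and $K_X\cdot\Gamma=b(b-3)$. Hence
$$\varepsilon(K_X+mL,x)\leq\frac{b(b-3)+m}{b-1},$$
which is $O(\sqrt m)$ when $b$ is close to $\sqrt m$.

\vspace{3ex}

\noindent{\Large\bf References}

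\vspace{1ex}

\begingroup
\parindent0pt
\parskip1ex

[Amb03] F. Ambro --- {\it Quasi-log varieties} --- Proc. Steklov Inst. Math. {\bf 240} (2003) 214-233.

[BFJ08] S. Boucksom, C. Favre, M. Jonsson --- {\it Valuations and plurisubharmonic singularities} --- Publ. RIMS {\bf 44} (2008) 449-494.

[Bou02] S. Boucksom --- {\it On the volume of a line bundle} --- Internat. J. Math. {\bf 13} (2002) 1043-1063.

[Bou04] S. Boucksom --- {\it Divisorial Zariski decompositions on compact complex manifolds} --- Ann. Sci. \'Ecole Norm. Sup. {\bf 37} (2004) 45-76.

[BP12] B. Berndtsson, M. P\u aun --- {\it Quantitative extensions of pluricanonical forms and closed positive currents} --- Nagoya Math. J. {\bf 205} (2012) 25-65.

[CDM17] J. Cao, J.-P. Demailly, S. Matsumura --- {\it A general extension theorem for cohomology classes on non reduced analytic subspaces} --- Sci. China Math. {\bf 60} (2017) 949-962.

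[Dem92] J.-P. Demailly --- {\it Regularization of closed positive currents and intersection theory} --- J. Algebraic Geom. {\bf 1} (1992) 361-409.

[Dem93] J.-P. Demailly --- {\it A numerical criterion for very ample line bundles} --- J. Differential Geom. {\bf 37} (1993) 323-374.

[Dem16] J.-P. Demailly --- {\it Extension of holomorphic functions defined on non reduced analytic subvarieties} --- arXiv:1510.05230.

[dFEM04] T. de Fernex, L. Ein, M. Musta\c t\u a --- {\it Multiplicities and log canonical threshold} --- J. Algebraic Geom. {\bf 13} (2004) 603-615.

[DHP24] O. Das, C. Hacon, M. P\u aun --- {\it On the 4-dimensional minimal model program for K\"ahler varieties} --- Adv. Math. {\bf 443} (2024).

[DK01] J.-P. Demailly, J. Koll\'ar --- {\it Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds} --- Ann. Sci. \'Ecole Norm. Sup. {\bf 34} (2001) 525-556.

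[DP04] J.-P. Demailly, M. P\u aun --- {\it Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold} --- Ann. of Math. {\bf 159} (2004) 1247-1274.

[Fuj11] O. Fujino --- {\it Fundamental theorems for the log minimal model program} --- Publ. RIMS {\bf 47} (2011) 727-789.

[Fuj22] O. Fujino --- {\it Minimal model program for projective morphisms between complex analytic spaces} --- arXiv:2201.11315.

[GZ15] Q. Guan, X. Zhou --- {\it A proof of Demailly's strong openness conjecture} --- Ann. of Math. {\bf 182} (2015) 605-616.

[Han26] J. Han --- {\it A linear bound for Fujita's freeness conjecture} --- arXiv:2609.01574.

[HP24] C. Hacon, M. P\u aun --- {\it On the canonical bundle formula and adjunction for generalized K\"ahler pairs} --- arXiv:2404.12007.

[Laz04] R. Lazarsfeld --- {\it Positivity in Algebraic Geometry I, II} --- Springer, 2004.

[Man93] L. Manivel --- {\it Un th\'eor\`eme de prolongement $L^2$ de sections holomorphes d'un fibr\'e hermitien} --- Math. Z. {\bf 212} (1993) 107-122.

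[Nak87] N. Nakayama --- {\it The lower semi-continuity of the plurigenera of complex varieties} --- Adv. Stud. Pure Math. {\bf 10} (1987) 551-590.

[OAI26] OpenAI --- {\it Fujita's freeness conjecture} --- preprint, September 2026, github.com/openai/math.

[OT87] T. Ohsawa, K. Takegoshi --- {\it On the extension of $L^2$ holomorphic functions} --- Math. Z. {\bf 195} (1987) 197-204.

[Ou25] W. Ou --- {\it A characterization of uniruled compact K\"ahler manifolds} --- arXiv:2501.18088.

[OX12] Y. Odaka, C. Xu --- {\it Log-canonical models of singular pairs and its applications} --- Math. Res. Lett. {\bf 19} (2012) 325-334.

[Pau98] M. P\u aun --- {\it Sur l'effectivit\'e num\'erique des images inverses de fibr\'es en droites} --- Math. Ann. {\bf 310} (1998) 411-421.

[Pop05] D. Popovici --- {\it $L^2$ extension for jets of holomorphic sections of a Hermitian line bundle} --- Nagoya Math. J. {\bf 180} (2005) 1-34.

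[Pop08] D. Popovici --- {\it Regularization of currents with mass control and singular Morse inequalities} --- J. Differential Geom. {\bf 80} (2008) 281-326.

[PS14] M. Popa, C. Schnell --- {\it On direct images of pluricanonical bundles} --- Algebra Number Theory {\bf 8} (2014) 2273-2295.

[Ram73] C. P. Ramanujam --- {\it On a geometric interpretation of multiplicity} --- Invent. Math. {\bf 22} (1973) 63-67.

\endgroup

\end{document}
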